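# PROPAGATION OF SINGULARITIES FOR FRIEDRICHS SYSTEMS ON MANIFOLDS WITH TIMELIKE BOUNDARY

Claude

*Autonomous unpublished manuscript*

**Abstract.** A propagation of singularities theorem is proved for all Friedrichs systems of constant characteristic with admissible boundary conditions. The boundary may be characteristic, the characteristics may change multiplicity and touch the boundary to any order, and no Lopatinskii condition is imposed. Singularities travel, without loss of derivatives, along curves determined by the principal symbol and the boundary space. A characteristic boundary also carries singularities which the boundary wave front set does not detect, and these are shown to follow a second family of curves. Finally, the rays are computed in some examples.

## 1 Introduction

Once a hyperbolic problem is known to be well-posed, the next question is where its solutions are singular. Without boundary, singularities travel along bicharacteristics [7], and along solutions of a differential inclusion where characteristics cross [20]. With boundary, transversal reflection was analysed in [12, 18], and scalar second-order operators in [14, 11, 19]. For symmetric hyperbolic systems with dissipative boundary conditions, the most general results are due to Ivrii. He treated noncharacteristic boundaries in [8] (see also [10, Chapter 3]) and a special class of characteristic problems in [9]. Defect measures for systems are studied in [1]. Theorems of this kind also underlie the Hadamard condition for quantum fields on spacetimes with timelike boundary: see [4, 5], and [3] for a construction which avoids them.

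Ginoux and Murro [6] solved the Cauchy problem for Friedrichs systems with admissible boundary conditions on globally hyperbolic manifolds with timelike boundary, and asked for a propagation of singularities theorem. Their class allows the boundary to be characteristic, as it is for a gas or a plasma enclosed by a wall. In that case part of the solution has no boundary trace, waves of arbitrarily high normal frequency can run along the boundary, and the model problem on a normal half-line can have an infinite-dimensional kernel.

The aim of this paper is to answer their question for the whole class. The answer is stated in terms of *rays* (Definition 2.4). These are Lipschitz curves in the b-cotangent bundle whose velocity is an average of group velocities of three kinds of waves:

- plane waves;
- surface waves, such as Rayleigh waves;
- slow waves of infinite normal frequency, which exist only at a characteristic boundary.

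We call a curve defined on $(-L,0]$ *past inextendible* if $L=\infty$ or if its base point leaves every compact set as the parameter tends to $-L$.

**Theorem 1.1 (Propagation of singularities).** *Let $\mathsf S$ be a symmetric system of constant characteristic on a manifold $\mathsf M$ with boundary, and let $\mathsf B$ be a future admissible boundary space. Let $\Psi$ be a strong solution of*
$$\mathsf S\Psi=f,\qquad \Psi|_{\partial\mathsf M}\in\mathsf B,$$
*and let $0<s\le\infty$. Then every point of $\mathrm{WF}^s_b(\Psi)\setminus\mathrm{WF}^s_b(f)$ is the endpoint of a ray contained in $\mathrm{WF}^s_b(\Psi)$ which is past inextendible or starts at a point of $\mathrm{WF}^s_b(f)$. If $\mathsf B$ is also past admissible, the same holds towards the future.*

The set $\mathrm{WF}^\infty_b$ measures regularity under vector fields tangent to the boundary. At a characteristic boundary this is weaker than smoothness. Our second main result accounts for the difference by means of *layer rays*, which are curves in $\partial\mathsf M$ (Definition 2.4).

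**Theorem 1.2 (Boundary layers).** *In the setting of Theorem 1.1, let $F$ be the union of $\operatorname{sing\,supp}f$ and the projection of $\mathrm{WF}^\infty_b(\Psi)$ to $\mathsf M$. Then every point of $\operatorname{sing\,supp}\Psi\setminus F$ lies on $\partial\mathsf M$. It is the endpoint of a layer ray contained in $\operatorname{sing\,supp}\Psi$ which is past inextendible or starts at a point of $F$.*

**Corollary 1.3 (Green operator).** *Let $\mathsf M$ be globally hyperbolic with timelike boundary, let $\mathsf S$ be symmetric hyperbolic, and let $\mathsf G^+$ be the Green operator of [6]. Let $f\in L^2$ have compact support.*

1. *Every point of $\mathrm{WF}^s_b(\mathsf G^+f)$ is reached by a ray starting in $\mathrm{WF}^s_b(f)$.*
2. *Every point of $\operatorname{sing\,supp}\mathsf G^+f$ is reached by a layer ray starting in $\operatorname{sing\,supp}f$, or by the projection of a ray starting in $\mathrm{WF}^\infty_b(f)$ followed by a layer ray.*

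*Curves of length zero are allowed.*

For nowhere characteristic hyperbolic systems, Theorem 1.1 is close to the results of [8, 10]. To our knowledge, no propagation theorem was known for general characteristic boundaries, and Theorem 1.2 has no analogue in the noncharacteristic case. Layer singularities occur for every hyperbolic system with characteristic boundary (Proposition 6.2), and ordinary singularities can create them (Section 7.3).

Theorem 1.1 does not assert that every ray carries a singularity. In particular, as in [11, 19], rays may creep along a concave boundary. For the scalar Dirichlet problem such rays are excluded in [14]; we do not prove that refinement for systems.

The proof is organized as follows. In Section 2 we define the rays. In Section 3 we enlarge phase space so that different normal frequencies are kept apart up to the boundary, and we prove an inequality on the half-line. Giving each real normal frequency its own normal direction is an idea of Ivrii; here these frequencies may form an unbounded continuum. In Section 4 we build an operator calculus for the enlarged phase space and prove a microlocal energy inequality, with a commutant of the type used in [14, 19]. Sections 5 and 6 contain the proofs of the main results, and Section 7 the examples.

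### Notation and convention

- $\mathsf M$ is a smooth manifold with boundary of dimension $n+1$, and $\mathsf n^\flat$ is an outward conormal. A Lorentzian metric is needed only when hyperbolicity is assumed.
- $\mathsf E\to\mathsf M$ is a complex vector bundle with a positive definite Hermitian metric $\langle\cdot,\cdot\rangle$. Real bundles are complexified. For indefinite metrics see [6, Section 2.1].- $(\cdot|\cdot)$ and $\|\cdot\|$ are the $L^2$ product and norm, and $D=-i\partial$.
- A collar $\partial\mathsf M\times[0,1)\ni(y,z)$ is fixed, and $x=(y,z)$.
- $v^+$ is the extension by zero of a function $v$ defined for $z\ge0$.

## 2 Geometric preliminaries

### 2.1 Friedrichs systems and their normal form

We use the terminology of [6].

**Definition 2.1.** A first-order operator $\mathsf S$ on $\mathsf E$ is a *symmetric system* if its principal symbol $\sigma_{\mathsf S}(\xi)$ is Hermitian. It is *hyperbolic* if moreover $\sigma_{\mathsf S}(\xi)>0$ for future-directed timelike $\xi$. It has *constant characteristic* if $\mathsf K:=\ker\sigma_{\mathsf S}(\mathsf n^\flat)$ has constant rank on $\partial\mathsf M$.

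A smooth subbundle $\mathsf B\subset\mathsf E|_{\partial\mathsf M}$ is *future admissible* if $\langle\sigma_{\mathsf S}(\mathsf n^\flat)\cdot,\cdot\rangle\ge0$ on $\mathsf B$ and the rank of $\mathsf B$ is the number of nonnegative eigenvalues of $\sigma_{\mathsf S}(\mathsf n^\flat)$. It is *past admissible* if it is future admissible for $-\mathsf S$.

By maximality, $\mathsf K\subset\mathsf B$. For $\Psi,f\in L^2_{\rm loc}$, we call $\Psi$ a *strong solution* if locally there are smooth $\Psi_j$, with boundary values in $\mathsf B$, such that $\Psi_j\to\Psi$ and $\mathsf S\Psi_j\to f$ in $L^2$. Weak solutions are strong by [15].

Near a boundary point, choose coordinates $y$ and an orthonormal frame in which $\mathsf K\subset\mathsf B$ are constant subspaces. Then
$$\mathsf S=A(y)\partial_z+\sum_{j=1}^nc_j(x)\partial_{y_j}+c_0(x)\,z\partial_z+C(x),\tag{2.1}$$
with $A=\sigma_{\mathsf S}(dz)|_{z=0}$ and $c_0,\dots,c_n$ Hermitian. An interior chart is put in this form, with $A=0$, by placing it in $\{z>0\}$.

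Let $\Pi$ be the orthogonal projection onto $\mathsf K^\perp$. Then $A=\Pi A\Pi$, and $A^{-1}$ denotes its inverse on $\mathsf K^\perp$. Set
$$T(x,\eta,\mu)=\sum_jc_j(x)\eta_j+c_0(x)\mu,\qquad N=-A^{-1}\Pi T .$$
The principal symbol is $A\zeta+T(x,\eta,z\zeta)$. Since $A\le0$ on $\mathsf B$, Green's identity gives
$$\operatorname{Re}(\mathsf Sw|w)\ge-C\|w\|^2\tag{2.2}$$
for all smooth $w$ supported in the chart with $w(\cdot,0)\in\mathsf B$.

### 2.2 The b-wave front set

The b-cotangent bundle ${}^bT^*\mathsf M$, from which we always remove the zero section, has coordinates $\rho=(y,z,\eta,\mu)$. The natural map $\iota$ from $T^*\mathsf M$ is given by $\mu=z\zeta$. It is a diffeomorphism over the interior. Over the boundary its image is $T^*\partial\mathsf M=\{z=\mu=0\}$.

For $s<\infty$, we have $\rho\notin\mathrm{WF}^s_b(u)$ if $Qu\in L^2$ for some b-pseudodifferential operator $Q$ of order $s$ which is elliptic at $\rho$; see [13], [7, §18.3] and [19]. The set $\mathrm{WF}^\infty_b(u)$ is the closure of the union of these sets. Over the interior they are the usual wave front sets.

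### 2.3 Modes and rays

**Definition 2.2.** The *modes* at $\rho$ and their *velocities*, which are tangent vectors at $\rho$, are the following.

(a) A *bulk mode* is a covector $\xi$ with $\iota(\xi)=\rho$, together with a unit vector $r\in\ker\sigma_{\mathsf S}(\xi)$. Its velocity is the image under $d\iota$ of the Hamilton vector at $\xi$ of $\langle\sigma_{\mathsf S}\tilde r,\tilde r\rangle$, where $\tilde r$ is a section extending $r$.

(b) For $\rho$ over $\partial\mathsf M$, a *slow mode* is a unit vector $r\in\mathsf K$ with $(1-\Pi)T(\rho)r=0$. Its velocity is the Hamilton vector in $(y,\eta)$, at fixed $z=0$ and $\mu$, of $\langle T\tilde r,\tilde r\rangle$, where $\tilde r$ is a section of $\mathsf K$ extending $r$.

(c) For $\rho=(y,\eta)\in T^*\partial\mathsf M$, put $P_\rho=A(y)D_z+T(\rho)$ on
$$\mathcal D=\{\phi\in L^2(\mathbb R_+;\mathsf E_y):\ \Pi\phi\in H^1,\ \Pi\phi(0)\in\mathsf B\}.$$
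A *surface mode* is a unit vector $\phi\in\mathcal D$ with $P_\rho\phi=0$. Its velocity is the Hamilton vector on $T^*\partial\mathsf M$ of $\rho'\mapsto\operatorname{Re}(P_{\rho'}g\phi|g\phi)$. Here $g(y'):\mathsf E_y\to\mathsf E_{y'}$ is a smooth family of isomorphisms respecting $\mathsf K$ and $\mathsf B$, with $g(y)=1$.

All three velocities are given in a chart by one matrix-valued vector field,
$$\mathbf H=\sum_j\Big(c_j\,\partial_{y_j}-\big(\partial_{y_j}T+(\partial_{y_j}A)N\big)\partial_{\eta_j}\Big)+(A+zc_0)\,\partial_z+(AN-z\partial_zT)\,\partial_\mu .\tag{2.3}$$

**Lemma 2.3.** *The velocities do not depend on the choice of $\tilde r$, $g$ or the frame. They equal $\operatorname{Re}\langle\mathbf Hr,r\rangle$ in cases (a) and (b), and $\operatorname{Re}(\mathbf H\phi|\phi)$ in case (c).*

*Proof.* In (a) and (b), the first variation with respect to $\tilde r$ vanishes because $r$ is a null vector. At $z=0$, the compression of $c_0$ to $\mathsf K$ is given by $\partial_z\langle\sigma_{\mathsf S}(dz)\tilde r,\tilde r\rangle$. This does not depend on the extension of $r$ into $z>0$, because $Ar=0$. The formula follows in (a) from $\zeta\Pi r=Nr$ and $\dot\mu=\dot z\zeta+z\dot\zeta$. It follows in (b) because $A$ and $\partial_yA$ take values in $\mathsf K^\perp$.

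In (c), for every $a\ge0$ the function $\langle A\phi(z+a),\phi(z)\rangle$ is constant in $z$ by the equation. It is also integrable, hence zero. So $\langle A\phi,\phi\rangle=0$ and $\langle AD_z\phi,\phi\rangle=0$. Together with $D_z\Pi\phi=N\phi$, this gives the formula for constant $g$.

Changing $g$ adds terms $\operatorname{Re}(P_\rho G\phi|\phi)$, where $G$ preserves $\mathsf K$ and $\mathsf B$. Integration by parts reduces them to $\langle AG\,\Pi\phi(0),\Pi\phi(0)\rangle$. This vanishes because $\Pi\phi(0)$ is a null vector of a semidefinite form on $\mathsf B$. ∎

**Definition 2.4.** Let $V_\xi$ be the convex hull of the velocities of the bulk modes at the covector $\xi$.

- Over the interior, put $V(\rho)=V_\xi$, where $\iota(\xi)=\rho$.
- Over the boundary, let $V(\rho)$ be the closed convex hull of the velocities of the slow and surface modes at $\rho$ and of the sets $V_\xi\cap\{\dot z=0\}$ with $\iota(\xi)=\rho$.

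A *ray* is a locally Lipschitz curve $\gamma$ in ${}^bT^*\mathsf M$ with $\dot\gamma\in V(\gamma)$ almost everywhere.

For $p\in\partial\mathsf M$, let $V_{\mathsf K}(p)\subset T_p\partial\mathsf M$ be the convex hull of the vectors $\xi\mapsto\langle\sigma_{\mathsf S}(\xi)r,r\rangle$ with $r\in\mathsf K_p$, $|r|=1$. A *layer ray* is a locally Lipschitz curve $c$ in $\partial\mathsf M$ with $\dot c\in V_{\mathsf K}(c)$ almost everywhere.

The base component of every velocity is an average of vectors $\langle\sigma_{\mathsf S}(\cdot)r,r\rangle$. Hence, for hyperbolic $\mathsf S$, rays and layer rays project to future-directed causal curves.

## 3 The model problem

We work in one chart. Fix $\nu=(\nu_1,\dots,\nu_m)\in C_c^\infty(\mathbb R;\mathbb R^m)$ and introduce the additional coordinates
$$\omega=z\,\nu(\zeta).$$
As a function of $\rho$, we have $\omega=z\nu(\mu/z)$ for $z>0$ and $\omega=0$ for $z=0$. This function is Lipschitz, and it is smooth outside $T^*\partial\mathsf M$.

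We extend the velocities by a component $\dot\omega$. For a bulk mode it is $\langle(\mathbf H\omega)r,r\rangle$, where
$$\mathbf H\omega:=(A+zc_0)\nu(\zeta)-z(\partial_zT+\zeta c_0)\nu'(\zeta).\tag{3.1}$$
This is the derivative of $z\nu(\zeta)$ along the Hamilton vector, and at $z=0$ it equals $\nu(\zeta)\dot z$. For slow and surface modes we put $\dot\omega=0$.

Let $\widehat V(\rho)$ be the closed convex hull of the extended velocities of *all* modes at $\rho$. By Lemma 2.3 these sets are compact and locally bounded. They may be empty.

Write $\nu_l(\zeta)=\int\check\nu_l(\theta)e^{i\theta\zeta}d\theta$ and $\kappa_l(z)=z\check\nu_l(-z)$. Let
$$\ell=\ell_0(\dot\rho)+\sum_l\lambda_l\dot\omega_l$$
be an affine function of the extended velocity. Let $M=\ell_0(\mathbf H(\rho))$, the constant term of $\ell_0$ being read as a multiple of the identity. For $\rho\in T^*\partial\mathsf M$ define $\mathcal M_\rho:\mathcal D\to L^2(\mathbb R_+)$ by
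$$\mathcal M_\rho\phi=M\phi+\sum_l\lambda_l\big(A\,\nu_l(D_z)\phi^++\kappa_l(z)A\phi(0)\big).$$
It is bounded for the graph norm of $P_\rho$, which is equivalent to $\|\phi\|+\|\Pi\phi'\|$.

**Lemma 3.1 (Half-line inequality).** *If $\ell>0$ on $\widehat V(\rho)$, there are $c,C>0$ such that*
$$\operatorname{Re}(\mathcal M_\rho\phi|\phi)\ge c\|\phi\|^2-C\|P_\rho\phi\|^2\qquad\text{for all }\phi\in\mathcal D.$$

*Proof.* Put $\nu_\ell=\sum\lambda_l\nu_l$. We first treat surface modes and plane waves separately.

Let $\phi$ be a surface mode and $\Theta=\nu_\ell(D_z)\phi^+$. Since $iP_\rho\phi^+=\delta(z)A\phi(0)$ on the line, we have $(\mathcal M_\rho-M)\phi=iP_\rho(z\Theta)$. The pairing of this function with $\phi$ over $[0,R]$ equals $R\langle A\Theta(R),\phi(R)\rangle$. This tends to zero along a sequence $R\to\infty$, because $\langle A\Theta,\phi\rangle$ is integrable. Hence
$$\operatorname{Re}(\mathcal M_\rho\phi|\phi)=\ell(\text{extended velocity of }\phi)\ge c.\tag{3.2}$$

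Next, after decreasing $c$, for all vectors $r$ and all real $\zeta$,
$$\operatorname{Re}\langle(M+\nu_\ell(\zeta)A)r,r\rangle\ge c|r|^2-C|(A\zeta+T)r|^2 .\tag{3.3}$$
Otherwise there are unit vectors $r_j\to r$ and numbers $\zeta_j$ with $(A\zeta_j+T)r_j\to0$, along which the left-hand side has a nonpositive limit. If a subsequence of $\zeta_j$ converges, $r$ is a bulk mode. If $|\zeta_j|\to\infty$, then $\Pi r=0$ and $(1-\Pi)Tr=0$, so $r$ is a slow mode. In both cases the limit is a value of $\ell$ on $\widehat V(\rho)$, a contradiction.

Now suppose the lemma is false. Then there are unit vectors $\phi_j\in\mathcal D$ with $P_\rho\phi_j\to0$ and $\limsup\operatorname{Re}(\mathcal M_\rho\phi_j|\phi_j)\le0$. We may assume that $\phi_j\rightharpoonup\phi$ in $\mathcal D$, so that $P_\rho\phi=0$ and $\Pi\phi_j(0)\to\Pi\phi(0)$. Put
$$\chi_j=\phi_j-\phi-e^{-z}\,\Pi(\phi_j-\phi)(0).$$
Then $\chi_j\rightharpoonup0$ in $\mathcal D$ and $\Pi\chi_j(0)=0$, so $P_\rho\chi_j^+\to0$ in $L^2(\mathbb R)$. Plancherel's theorem and (3.3) give $\operatorname{Re}(\mathcal M_\rho\chi_j|\chi_j)\ge c\|\chi_j\|^2-o(1)$. The cross terms between $\phi$ and $\chi_j$ tend to zero. With (3.2) we obtain
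$$\operatorname{Re}(\mathcal M_\rho\phi_j|\phi_j)\ge c\big(\|\phi\|^2+\|\chi_j\|^2\big)-o(1)=c-o(1),$$
a contradiction. ∎

**Lemma 3.2.** *If an affine function $\ell$ is positive on $\widehat V(\rho)$, then it is nonnegative on $\widehat V(\rho')$ for $\rho'$ near $\rho$. Consequently $\widehat V$ has closed graph.*

*Proof.* Consider modes at points $\rho_j\to\rho$. If they are bulk or slow modes, a subsequence converges to a bulk or slow mode at $\rho$, as in the proof of (3.3), and the extended velocities converge. Note that unbounded $\zeta_j$ force $\rho$ to lie over the boundary.

If they are surface modes $\phi_j$, then $\Pi\phi_j'$ is bounded. Hence $P_\rho\phi_j\to0$ and $(\mathcal M_{\rho_j}-\mathcal M_\rho)\phi_j\to0$. Lemma 3.1 and the identity in (3.2) show that $\ell$ is at least $c-o(1)$ on their velocities. ∎

The next lemma explains the role of $\omega$: a curve which stays on the boundary cannot be built by averaging incoming and outgoing waves with different $\zeta$.

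**Lemma 3.3.** *Let $\nu_1,\nu_2,\dots\in C_c^\infty(\mathbb R)$ span a dense subspace of $C_0(\mathbb R)$, and let $\widehat V_m$ be defined using the first $m$ of them. If $\rho\in T^*\partial\mathsf M$ and $(\mathbf v,0)\in\widehat V_m(\rho)$ for all $m$, then $\mathbf v\in V(\rho)$.*

*Proof.* Otherwise there is an affine $\ell_0$ with $\ell_0(\mathbf v)<0$ and $\ell_0>0$ on $V(\rho)$. Write $V_\zeta$ for $V_{\eta+\zeta dz}$. The image of $V_\zeta$ under $(\ell_0,\dot z)$ is compact, convex and disjoint from the half-line $\{\ell_0\le0,\ \dot z=0\}$. So there is a number $a_\zeta$ with $\ell_0+a_\zeta\dot z>0$ on $V_\zeta$.

By compactness, the same $a_\zeta$ works for nearby $\zeta$. For large $|\zeta|$ we can take $a_\zeta=0$, with a uniform lower bound, because bulk modes then accumulate only at slow modes. A partition of unity gives $a\in C_c^\infty(\mathbb R)$ with $\ell_0+a(\zeta)\dot z\ge c>0$ on every $V_\zeta$.

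Approximate $a$ uniformly by $\sum_{l\le m}\lambda_l\nu_l$. Then $\ell_0+\sum\lambda_l\dot\omega_l$ is positive on $\widehat V_m(\rho)$ and negative at $(\mathbf v,0)$, a contradiction. ∎

## 4 Microlocal energy inequality

We keep the chart and $\nu$ fixed, and write $X=(\rho,\omega)$. The main result of this section is the following.

**Theorem 4.1.** *Let $s<\infty$ and $X_0=(\rho_0,\omega(\rho_0))$. Let $\psi(X)$ be smooth and real, with $\psi(X_0)=0$ and $d\psi(X_0)>0$ on $\widehat V(\rho_0)$. Suppose that $\rho_0\notin\mathrm{WF}^s_b(f)$, and that $\psi(\rho,\omega(\rho))\ge0$ for all $\rho\in\mathrm{WF}^s_b(\Psi)$ near $\rho_0$. Then $\rho_0\notin\mathrm{WF}^s_b(\Psi)$.*

Multiplying by a cutoff, we may assume that $\Psi$ is supported in the chart. We extend the coefficients in (2.1) to $\mathbb R^{n+1}$ with bounded derivatives, keeping the stated properties of $A$. The proof requires operators which depend on both $zD_z$ and $D_z$.

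### 4.1 An operator calculus

A *symbol* is a matrix function
$$a=a_0(x,\eta,\mu)+a_1(x,\eta,\mu,\zeta),\qquad a_0,a_1\in C_c^\infty,$$
in which $\mu$ and $\zeta$ are independent variables. It is a *b-symbol* if $a_1=0$, and it is *regular* if $a_1=0$ at $z=0$. Write
$$a=\int\check a(x,\theta)\,e^{i(\theta_1\cdot\eta+\theta_2\mu+\theta_3\zeta)}d\theta ,$$
so that $\check a_0$ contains a factor $\delta(\theta_3)$. Fix $\chi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ near $0$. For $0<h\le1$ set
$$\operatorname{Op}(a)U(x)=\int\chi(h\theta_2)\,\check a(x,\theta)\,U(x_\theta)\,d\theta,\qquad x_\theta=\big(y+h\theta_1,\ (1+h\theta_2)z+h\theta_3\big).$$
For $v$ defined on the half-space, let $Q_av$ be the restriction of $\operatorname{Op}(a)v^+$ to $z>0$. We put $\mathbf D=(hD_y,hzD_z)$.

For b-symbols, $Q_a$ is the usual semiclassical b-quantization. We use two standard facts about it (cf. [7, §18.3], [19]).

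- If an operator $R$ of that calculus is microsupported where a b-symbol $g$ is identically $1$, then $R=RQ_g+O(h^\infty)$.
- Let $a$ be a scalar b-symbol supported away from the zero section. The integral $\int_0^1h^{-2s-1}\|Q_au\|^2dh$ is finite if $\operatorname{supp}a$ misses $\mathrm{WF}^s_b(u)$. Conversely, if it is finite then $\{a\ne0\}$ misses $\mathrm{WF}^s_b(u)$.

**Lemma 4.2.** *The following hold in operator norm on $L^2$.*

(i) *$Q_a^*=Q_{a^*}+O(h)$ and $\|Q_a\|\le2\sup|a|+O(h^{1/2})$. If $a$ or $b$ is regular, then $Q_aQ_b=Q_{ab}+O(h)$. The product rule also holds when one factor is a component of $\mathbf D$, or $v\mapsto\nu_l(hD_z)v^+$ with the other factor regular.*

(ii) *If $a(x,\eta,z\zeta,\zeta)=0$ for $z>0$, then $Q_a=O(h)$.*

(iii) *Let $a$ be scalar and regular, and let $v$ be smooth with compact support in $\{z\ge0\}$. Then so is $Q_av$, and its boundary value is $a_0(y,0,hD_y,0)v(\cdot,0)$. In particular $Q_a$ preserves the boundary condition.*

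*Proof.* The map $U\mapsto U(x_\theta)$ has norm $|1+h\theta_2|^{-1/2}$. So $\operatorname{Op}(a)$ is uniformly bounded by Minkowski's inequality. We have $(x_\theta)_{\theta'}=x_{\theta''}$ with
$$\theta''=\theta+\theta'+h\theta_2'\,(0,\theta_2,\theta_3).$$
Change variables to $\theta''$ and apply Taylor's formula to the rapidly decreasing kernels. This gives $\operatorname{Op}(a)\operatorname{Op}(b)=\operatorname{Op}(ab)+O(h)$, and the adjoint is treated in the same way. The rules for $\mathbf D$ follow by differentiating under the integral and integrating by parts in $\theta$. The norm bound follows by quantizing $(4\sup|a|^2-a^*a)^{1/2}$.

The operator $\operatorname{Op}(a_0)$ preserves both half-spaces. If $z$ and $(1+h\theta_2)z+h\theta_3$ have opposite signs, then $|z|\le2h|\theta_3|$. For regular $a$ the symbol $a_1$ is divisible by $z$, so the part of $\operatorname{Op}(a)$ which connects the two half-spaces is $O(h)$. This proves (i).

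Removing the factor $\chi$ changes $\operatorname{Op}(a)$ by $O(h^\infty)$, since $|1+h\theta_2|^{-1/2}$ is locally integrable. The result is the ordinary left quantization of $a(x,\eta,z\zeta,\zeta)$, which proves (ii).

For (iii), note that $\operatorname{Op}(a_1)v^+$ is smooth and vanishes at $z=0$. ∎

A function $F\in C_c^\infty$ of $X$ is identified with the regular symbol $F(\rho,z\nu(\zeta))$. The symbol $\mathbf HF$ is defined by (2.3), (3.1) and the chain rule. We write $F_l=\partial F/\partial\omega_l$ and set
$$\Gamma_lw=\kappa_l(z/h)\,A(y)\,w(y,0),\qquad\|v\|_*=\|v\|+\|\mathbf Dv\|+\|\mathsf Sv\|.$$
By (2.1) and the trace inequality in $z$,
$$hD_z\Pi v=N(x,\mathbf D)v+O(h)\|v\|_*,\qquad h^{1/2}\|\Pi v(\cdot,0)\|\le C\big(\|v\|+\|hD_z\Pi v\|\big).\tag{4.1}$$

**Lemma 4.3.** *Let $F,G\in C_c^\infty$ be real functions of $X$, and let $v$ be smooth and compactly supported. Then*
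$$\mathsf SQ_Fv=Q_F\mathsf Sv+Q_{\mathbf HF}v+\sum_l\Gamma_lQ_{F_l}v+O(h)\|v\|_*,\tag{4.2}$$
$$Q_G\Gamma_lQ_Fv=\Gamma_lQ_{GF}v+O(h)\|v\|_* .\tag{4.3}$$
*Moreover, $w=Q_Fv$ satisfies $\|\mathsf Sw\|=O(1)\|v\|_*$ and*
$$\|\mathbf Dw\|+\|hD_z\Pi w\|+\|\Gamma_lw\|\le C\|w\|+O(h)\|v\|_*,\tag{4.4}$$
*where $C$ depends on $F$ only through a compact set containing its support.*

*Proof.* Let $a$ be the symbol of $F$. From the definition of $\operatorname{Op}$,
$$[\partial_{y_j},\operatorname{Op}(a)]=\operatorname{Op}(\partial_{y_j}a),\qquad[z\partial_z,\operatorname{Op}(a)]=\operatorname{Op}(z\partial_za-\zeta\partial_\zeta a),$$
and, for a function $c(x)$,
$$[c,\operatorname{Op}(a)]=ih\operatorname{Op}\big(\partial_yc\cdot\partial_\eta a+\partial_zc\,(z\partial_\mu a+\partial_\zeta a)\big)+O(h^2).$$
These formulas give the terms of $\mathbf HF$ which do not contain $A$, with error $O(h)\|v\|_*$.

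For the normal derivative, we use $\partial_z(v^+)=(\partial_zv)^++\delta(z)v(y,0)$ and obtain
$$A\partial_zQ_av=AQ_{\partial_za}v+AQ_a\partial_zv+AQ_{\partial_\mu a}hD_zv+\mathcal K,$$
where $\mathcal K$ is the contribution of the delta function. Only $\Pi v$ enters this formula. Commuting $A$ through $Q_a$ in the second term and using (4.1), we get $Q_aA\partial_zv$ and the remaining terms of $\mathbf HF$.

The part $a_0$ contributes nothing to $\mathcal K$ in $z>0$. Write $a_1=za_2$, so that $a_2=\sum F_l\nu_l$ at $z=0$. Then
$$\mathcal K=\frac zh\,A(y)\int\chi(h\theta_2)(1+h\theta_2)\,\check a_2\Big(y,z,\theta_1,\theta_2,-(1+h\theta_2)\frac zh\Big)v(y+h\theta_1,0)\,d\theta_1d\theta_2 .$$
The kernel decreases rapidly in $z/h$ and $\theta$. Replacing $h\theta_2$ by $0$, and the second argument of $\check a_2$ by $0$, therefore causes an error $O(h^{3/2})\|\Pi v(\cdot,0)\|=O(h)\|v\|_*$. By Lemma 4.2(iii), what remains is $\sum\Gamma_lQ_{F_l}v$. This proves (4.2).

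The same two replacements show that, for a function $g(y)$,
$$Q_G\big(\kappa_l(z/h)g\big)=\kappa_l(z/h)\,G(y,0,hD_y,0,0)g+O(h^{3/2})\|g\|.$$
The tangential calculus now gives (4.3).

Finally, (4.2) bounds $\|\mathsf Sw\|$. Lemma 4.2(i), with a fixed cutoff equal to $1$ on $\operatorname{supp}F$, bounds $\|\mathbf Dw\|$. The rest of (4.4) follows from (4.1) applied to $w$. ∎

### 4.2 Proof of Theorem 4.1

The theorem is trivial for $s\le0$. By induction in steps of $\frac12$, we may assume that $\rho_0\notin\mathrm{WF}_b^{s-1/2}(\Psi)$. If $\rho_0\notin T^*\partial\mathsf M$, then $\omega$ is a smooth function of $\rho$ near $\rho_0$. In that case we substitute it into $\psi$ and assume $m=0$.

**Step 1: the commutant.** Let $\tilde\psi=\psi+|X-X_0|^2$. Let $\chi_0(\tau)=e^{-1/\tau}$ for $\tau>0$ and $\chi_0(\tau)=0$ otherwise. Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For small $\delta>0$ define
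$$F=\chi_0(\delta-\tilde\psi)\,\chi_1(\psi/\delta),\qquad b=\frac F{\delta-\tilde\psi},\qquad b'=\frac F{(\delta-\tilde\psi)^2},\qquad e=\frac1\delta\,\chi_0(\delta-\tilde\psi)\,\chi_1'(\psi/\delta).$$
These functions are smooth and supported in $|X-X_0|^2\le3\delta$. On $\operatorname{supp}e$ we have $\psi\le-\delta$. Moreover,
$$dF=-b'\,d\tilde\psi+e\,d\psi,\qquad Fb'=b^2 .$$
Below, $c$ and $C$ are independent of $\delta$, the $O(h)$ terms may depend on $\delta$, and $h$ is small in terms of $\delta$.

Let $v$ be smooth and compactly supported with $v(\cdot,0)\in\mathsf B$, and put $w=Q_bv$. Suppose that a function $q(\rho,\zeta)$ is $O(\delta^{1/2})$ where $|X-X_0|^2\le4\delta$, and that $q$ times a cutoff in $X$ is a symbol. Then Lemma 4.2(i) gives
$$\|Q_{qb}v\|\le C\delta^{1/2}\|w\|+O(h)\|v\|.\tag{4.5}$$
In particular this applies to $Q_Fv$, with $q=\delta-\tilde\psi$.

Apply (2.2) to $Q_Fv$ and insert (4.2). By Lemma 4.2(i) and (4.3), the pair of factors $(b',F)$ in the resulting products can be replaced by $(b,b)$. The terms containing $e$ are estimated by (4.4). We find that
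$$\mathcal Q:=\operatorname{Re}\Big(Q_{b\mathbf H\tilde\psi}v+\sum_l\Gamma_lQ_{b\tilde\psi_l}v\ \Big|\ w\Big)$$
satisfies
$$\mathcal Q\le C\delta\|w\|^2+C_\delta\big(\|Q_ev\|^2+\|Q_F\mathsf Sv\|^2+h\|v\|_*^2\big).\tag{4.6}$$

**Step 2: a lower bound.** Let $\ell=d\psi(X_0)$, and let $\mathcal M$ be the operator $\mathcal M_{\rho_0}$ of Section 3, acting in the variable $z/h$ for each fixed $y$. For $m=0$ it is just the matrix $M$. The function $w$ is supported in $|x-x_0|^2\le3\delta$. Freezing coefficients by means of (4.4) and (4.5), we obtain
$$|\mathcal Q-\operatorname{Re}(\mathcal Mw|w)|\le C\delta^{1/2}\|w\|^2+O(h)\|v\|_*^2 .$$
Let $P=A(y_0)hD_z+T(\rho_0)$. Since $h\mathsf Sw=O(h)\|v\|_*$, the same estimates give
$$\|Pw\|+\|(\mathbf D-(\eta_0,\mu_0))w\|\le C\delta^{1/2}\|w\|+O(h)\|v\|_* .\tag{4.7}$$
Call a function *small* if its norm is bounded by the right-hand side of (4.7). There are three cases.

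- If $\rho_0\in T^*\partial\mathsf M$, we apply Lemma 3.1 to $w(y,\cdot)$ and integrate in $y$.
- If $z_0>0$, then $(hD_z-\mu_0/z_0)w$ is small, and hence so is $\sigma_{\mathsf S}(\xi_0)w$, where $\iota(\xi_0)=\rho_0$. By assumption, $\operatorname{Re}\langle M\cdot,\cdot\rangle$ is positive definite on $\ker\sigma_{\mathsf S}(\xi_0)$.
- If $z_0=0$ and $\mu_0\ne0$, then $\mu_0\Pi w=z\,hD_z\Pi w-(hzD_z-\mu_0)\Pi w$ is small. So is $(1-\Pi)T(\rho_0)w=(1-\Pi)Pw$. The common kernel of $\Pi$ and $(1-\Pi)T(\rho_0)$ is spanned by the slow modes, and $\operatorname{Re}\langle M\cdot,\cdot\rangle$ is positive definite on it.

In each case,
$$\mathcal Q\ge(c-C\delta^{1/2})\|w\|^2-O(h)\|v\|_*^2 .$$
We now fix $\delta$ small. Together with (4.6), this gives the energy inequality
$$\|Q_bv\|^2\le C_\delta\big(\|Q_ev\|^2+\|Q_F\mathsf Sv\|^2+h\|v\|_*^2\big).\tag{4.8}$$

**Step 3: conclusion.** Choose scalar b-symbols $g,\tilde g$ with $g=1$ near the $\rho$-projection of $\operatorname{supp}F$ and $\tilde g=1$ near $\operatorname{supp}g$. For $\delta$ small enough, we can take $\operatorname{supp}\tilde g$ disjoint from $\mathrm{WF}^s_b(f)$, from $\mathrm{WF}_b^{s-1/2}(\Psi)$ and from the zero section.

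Let $u$ be a smooth approximant of $\Psi$ and put $v=Q_gu$. For b-symbols, the computation of Lemma 4.3 reads
$$[\mathsf S,Q_g]=Q_{\mathbf Hg}+hR_1+hR_2\mathsf S,$$
where $R_1,R_2$ are bounded semiclassical b-operators microsupported in $\operatorname{supp}g$. Also $F\,\mathbf Hg=0$. Hence, up to $O(h^\infty)(\|u\|+\|\mathsf Su\|)$,
$$\|v\|_*\le C_\delta\big(\|Q_{\tilde g}u\|+\|Q_{\tilde g}\mathsf Su\|\big),\qquad\|Q_F\mathsf Sv\|\le C_\delta\big(\|Q_{\tilde g}\mathsf Su\|+h\|Q_{\tilde g}u\|\big).$$

The compact set $\{\rho:(\rho,\omega(\rho))\in\operatorname{supp}e\}$ misses $\mathrm{WF}^s_b(\Psi)$ by hypothesis. Let $e_1$ be a b-symbol equal to $1$ on this set, whose support also misses $\mathrm{WF}^s_b(\Psi)$ and the zero section. By Lemma 4.2(ii), $Q_e=Q_eQ_{e_1}+O(h)$.

Finally, $b$ is positive for $\rho$ near $\rho_0$, uniformly in $\zeta$. So a b-symbol $a$ with $a(\rho_0)\ne0$ and sufficiently small support is a multiple of $b$ by a symbol. Inserting these facts in (4.8) and letting $u\to\Psi$, we get
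$$\|Q_a\Psi\|^2\le C_\delta\big(\|Q_{e_1}\Psi\|^2+\|Q_{\tilde g}f\|^2+h\|Q_{\tilde g}\Psi\|^2\big)+O(h^\infty).$$
The right-hand side is integrable against $h^{-2s-1}dh$. Thus $\rho_0\notin\mathrm{WF}^s_b(\Psi)$. ∎

## 5 Propagation along rays

To pass from hypersurfaces to curves we use a classical invariance principle, see [2, Chapter 4]. We include its short proof.

**Lemma 5.1.** *Let $\mathcal X$ be a closed subset of an open ball in $\mathbb R^d$, containing its centre $X_*$. Let $\mathcal V$ assign a compact convex set to each point of $\mathcal X$, and assume that $\mathcal V$ is bounded and has closed graph. Suppose that, whenever $\psi$ is smooth and $\psi|_{\mathcal X}$ has a local minimum at $X$, some $\mathbf v\in\mathcal V(X)$ satisfies $d\psi(\mathbf v)\le0$.*

*Then there is a Lipschitz curve $X:[-\varepsilon,0]\to\mathcal X$ with $X(0)=X_*$ and $\dot X\in\mathcal V(X)$ almost everywhere. Here $\varepsilon$ depends only on the radius of the ball and the bound for $\mathcal V$. Uniform limits in $\mathcal X$ of curves solving this inclusion also solve it.*

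*Proof.* Fix a step $\tau>0$ and put $x_0=X_*$. Given $x_i$, let $X_i$ be a nearest point of $\mathcal X$. The hypothesis, applied to $\psi=|\cdot-x_i|^2$, gives $\mathbf v_i\in\mathcal V(X_i)$ with $(x_i-X_i)\cdot\mathbf v_i\ge0$. Put $x_{i+1}=x_i-\tau\mathbf v_i$. Then
$$\operatorname{dist}(x_{i+1},\mathcal X)^2\le\operatorname{dist}(x_i,\mathcal X)^2+C\tau^2 .$$
For $i\tau\le\varepsilon$ the polygon therefore stays within $O(\tau^{1/2})$ of $\mathcal X$. As $\tau\to0$, a subsequence converges uniformly to a curve in $\mathcal X$, and the derivatives converge weakly. Since $\mathcal V$ is convex-valued with closed graph, Mazur's lemma shows that the limit, parametrized by $-i\tau$, solves the inclusion. The same argument proves the last statement. ∎

*Proof of Theorem 1.1.* Let first $s<\infty$. Fix $\rho_*\in\mathrm{WF}^s_b(\Psi)$ and a small ball around it which misses $\mathrm{WF}^s_b(f)$. Choose $\nu_1,\nu_2,\dots$ as in Lemma 3.3, and rescale them so that the sets $\widehat V_m$ are bounded on this ball uniformly in $m$.

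Let $\mathcal X$ be the graph of $\omega=(\omega_1,\dots,\omega_m)$ over $\mathrm{WF}^s_b(\Psi)$. By Lemma 3.2 and Theorem 4.1, the hypotheses of Lemma 5.1 hold for $\mathcal X$ and $\widehat V_m$. We obtain curves $\gamma_m:[-\varepsilon,0]\to\mathrm{WF}^s_b(\Psi)$ ending at $\rho_*$, with $\varepsilon$ independent of $m$, whose lifts $(\gamma_m,\omega\circ\gamma_m)$ solve the inclusion for $\widehat V_m$.

The set $\widehat V_{m+1}$ projects onto $\widehat V_m$. Hence a uniform limit $\gamma$ of a subsequence of the $\gamma_m$ solves the lifted inclusion for every $m$. At almost every parameter with $\gamma\notin T^*\partial\mathsf M$, this says that $\dot\gamma\in V(\gamma)$. At almost every parameter with $\gamma\in T^*\partial\mathsf M$, the Lipschitz functions $\omega_l\circ\gamma$ vanish together with their derivatives, and Lemma 3.3 gives $\dot\gamma\in V(\gamma)$. So $\gamma$ is a ray.

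For $s=\infty$, approximate $\rho_*$ by points of the sets $\mathrm{WF}_b^{s_j}(\Psi)$ with $s_j<\infty$, and take a uniform limit of the corresponding curves.

Now take a maximal ray $\gamma:(-L,0]\to\mathrm{WF}^s_b(\Psi)\setminus\mathrm{WF}^s_b(f)$ ending at $\rho_*$, and suppose it is not past inextendible. Its base point has locally bounded speed, so it converges as the parameter tends to $-L$. By (2.3) we have $|(\dot\eta,\dot\mu)|\le C|(\eta,\mu)|$, so $\gamma$ converges to a nonzero covector. By the local result and maximality, this limit belongs to $\mathrm{WF}^s_b(f)$.

The statement towards the future follows on replacing $\mathsf S$ by $-\mathsf S$, which reverses all velocities. ∎

## 6 Boundary layers

We now recover normal derivatives. The energy method for them is in the spirit of [17]; the point here is that only the compression of the symbol to $\mathsf K$ enters.

**Lemma 6.1.** *Let $p\in\partial\mathsf M\setminus F$, with $F$ as in Theorem 1.2. Let $\psi(y)$ be smooth and real, with $\psi(p)=0$ and $\langle\sigma_{\mathsf S}(d\psi)\cdot,\cdot\rangle$ positive definite on $\mathsf K_p$. If $\Psi$ is smooth on $\{\psi<0\}$ near $p$, then $\Psi$ is smooth near $p$.*

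*Proof.* Let $Z^\alpha$ denote products of the fields $\partial_{y_j}$ and $z\partial_z$. Since $p\notin F$, all $Z^\alpha\Psi$ lie in $L^2$ on a small neighbourhood $\mathcal N$ of $p$. Put $\mathsf L=\mathsf S-A\partial_z$, $\mathsf L_0=(1-\Pi)\mathsf L(1-\Pi)$ and $\Psi_0=(1-\Pi)\Psi$. The equation splits as
$$\partial_z\Pi\Psi=A^{-1}\Pi(f-\mathsf L\Psi),\qquad\mathsf L_0\Psi_0=(1-\Pi)(f-\mathsf L\Pi\Psi).\tag{6.1}$$
Let $\tilde\psi=\psi+|x-p|^2$. Shrink $\mathcal N$ so that the symbol of $\mathsf L_0$ at $d\tilde\psi$ is uniformly positive on $\mathsf K$. Choose $\delta$ so that $\{\tilde\psi\le\delta,\ \psi\ge-2\delta\}$ is compact in $\mathcal N$, and put $\mathcal U=\mathcal N\cap\{\tilde\psi<\delta\}$.

We prove by induction on $k$ that $\partial_z^kZ^\alpha\Psi\in L^2_{\rm loc}(\mathcal U)$ for all $\alpha$, boundary points included. Assume this up to order $k$. The first equation in (6.1) gives the claim for $\Pi\Psi$ at order $k+1$.

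For a given $m$, let $W=(\partial_z^{k+1}Z^\alpha\Psi_0)_{|\alpha|\le m}$. The second equation gives $\mathsf L_0W=RW+g$, with $R$ smooth and $g\in L^2_{\rm loc}(\mathcal U)$. By the induction hypothesis, $W_\epsilon=z(z+\epsilon)^{-1}W$ and its derivatives $Z^\beta W_\epsilon$ lie in $L^2_{\rm loc}(\mathcal U)$. Since $z\partial_z\log\big(z/(z+\epsilon)\big)$ is bounded, $W_\epsilon$ solves an equation of the same form, with bounds uniform in $\epsilon$.

Pair that equation with $\vartheta^2W_\epsilon$, where $\vartheta=(\delta'-\tilde\psi)_+^\Lambda\,\chi_1(\psi/\delta)$ and $0<\delta'<\delta$. There is no boundary term, because $\mathsf L_0$ differentiates only along fields tangent to $\partial\mathsf M$. The term containing $\chi_1'$ is supported where $\Psi$ is smooth. Hence
$$c\Lambda\|\vartheta W_\epsilon\|^2\le C\|\vartheta W_\epsilon\|^2+C_\Lambda ,$$
with $c$ and $C$ independent of $\Lambda$, and all constants independent of $\epsilon$. Taking $\Lambda$ large and letting $\epsilon\to0$ gives $\vartheta W\in L^2$, which completes the induction. Sobolev embedding shows that $\Psi$ is smooth on $\mathcal U$. ∎

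*Proof of Theorem 1.2.* The set $F$ is closed, and $\Psi$ is smooth at interior points outside $F$. By Lemma 6.1, the hypotheses of Lemma 5.1 hold locally in $\partial\mathsf M\setminus F$ for $\mathcal X=\operatorname{sing\,supp}\Psi$ and $\mathcal V=V_{\mathsf K}$. We extend the resulting curve maximally, as before. ∎

*Proof of Corollary 1.3.* By the energy estimate of [6, Section 3], $\mathsf G^+$ extends to compactly supported $f\in L^2$. The section $\mathsf G^+f$ is a strong solution supported in $J^+(\operatorname{supp}f)$.

The curves given by Theorems 1.1 and 1.2 are causal. If they end over $p$, they stay over the compact set $J^+(\operatorname{supp}f)\cap J^-(p)$. There a temporal function increases along them at a rate bounded below, so they are not past inextendible. Both statements follow. ∎

Layer singularities are present for every hyperbolic system with $\mathsf K\ne0$. For $\alpha>0$ and a section $a$ of $\mathsf K$ with an extension $\tilde a$, put
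$$\mathsf S_\alpha a=(1-\Pi)\big(z^{-\alpha}\,\mathsf S(z^\alpha\tilde a)\big)\big|_{z=0}.$$
This does not depend on $\tilde a$. It is a symmetric hyperbolic system on $\partial\mathsf M$, and its propagation cone is generated by $V_{\mathsf K}$. For related expansions at totally characteristic boundaries, see [16].

**Proposition 6.2.** *In the setting of Corollary 1.3, let $0<\alpha<1$ and let $a$ solve $\mathsf S_\alpha a=0$ with smooth compactly supported Cauchy data. On every time strip there is a strong solution of $\mathsf S\Psi=0$ with $\mathrm{WF}^\infty_b(\Psi)=\emptyset$ whose singular support contains $\operatorname{supp}a$.*

*Proof.* Start with $z^\alpha\tilde a$. Suppose that an approximate solution leaves an error $z^{\alpha+k}r_k+O(z^{\alpha+k+1})$. Add a term $z^{\alpha+k}\tilde a_k$ with $\mathsf S_{\alpha+k}a_k=-(1-\Pi)r_k$ and zero Cauchy data; for $k=0$ no such term is needed. This removes the $\mathsf K$-component of $r_k$. A term $z^{\alpha+k+1}a_k'$ then removes the other component, since $A$ is invertible on $\mathsf K^\perp$.

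Borel summation gives $\Psi'=z^\alpha(a+O(z))$, equal to $z^\alpha$ times a smooth section, such that $\mathsf S\Psi'$ is smooth and vanishes to infinite order at $\partial\mathsf M$. Cutting off at $z\sim\epsilon$ shows that $\Psi'$ is a strong solution. The source $\mathsf S\Psi'$ and zero initial data satisfy all compatibility conditions. By [6, Theorem 1.2], there is a smooth $\Psi''$ obeying the boundary condition with $\mathsf S\Psi''=\mathsf S\Psi'$ on the strip. Take $\Psi=\Psi'-\Psi''$. ∎

## 7 Examples

### 7.1 Transversal reflection

Suppose that there are no slow or surface modes at $\rho\in T^*\partial\mathsf M$, and that $A$ is definite on $\ker\sigma_{\mathsf S}(\xi)$ whenever $\iota(\xi)=\rho$. There are then finitely many $\xi$ with nonzero kernel. Choose $\nu_1$ to have the sign of $A$ at each of them.

By Lemma 3.2, $\omega_1$ increases strictly along the rays constructed in Section 5 while they are near $\rho$. These rays therefore reach $\rho$ from the interior with $\dot z<0$. So, if $\rho\notin\mathrm{WF}^s_b(f)$ and all incoming rays are free of $\mathrm{WF}^s_b(\Psi)$, then $\rho\notin\mathrm{WF}^s_b(\Psi)$. This is the reflection law of [12, 18], here for arbitrary multiplicities and characteristic boundaries.

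### 7.2 Magnetohydrodynamics and gas dynamics

Linearize ideal compressible magnetohydrodynamics about a smooth state with density $\varrho$, sound speed $c$, velocity $U$ and magnetic field $H$. Assume that $U$ and $H$ are tangent to a fixed wall. The unknown $r=(p,v,b,e)$ consists of the perturbations of pressure, velocity, magnetic field and entropy. With $|r|^2=|p|^2/(\varrho c^2)+\varrho|v|^2+|b|^2+|e|^2$, the symbol is
$$\langle\sigma_{\mathsf S}(\tau,\xi)r,r\rangle=(\tau+U\cdot\xi)|r|^2+2\operatorname{Re}\big((p+H\cdot b)\,\xi\cdot\bar v\big)-2(H\cdot\xi)\operatorname{Re}(v\cdot\bar b).$$
The space $\mathsf B=\{v\cdot\mathsf n=0\}$ is future and past admissible, and $\mathsf K=\{v\cdot\mathsf n=0,\ p+H\cdot b=0\}$.

Put $U_A=H/\sqrt\varrho$, and let $\eta$ now denote the spatial tangential frequency. Restricting the symbol to $\mathsf K$, we find that slow modes with $\mu=0$ occur exactly when
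$$\tau+U\cdot\eta\in\Big\{0,\ \pm U_A\cdot\eta,\ \pm\frac{c\,U_A\cdot\eta}{\sqrt{c^2+|U_A|^2}}\Big\}.$$
The nonzero values are the Alfvén and cusp resonances. Moreover,
$$V_{\mathsf K}=\{\partial_t+U+\lambda U_A:\ |\lambda|\le1\}.$$
Thus layer singularities move with the fluid and spread only along magnetic field lines, at most at the Alfvén speed.

For gas dynamics, take $H=0$ and drop $b$. If $\tau+U\cdot\eta\neq0$, the pressure of a surface mode would be a decaying exponential satisfying the Neumann condition, so there is no surface mode. If $\tau+U\cdot\eta=0$, the surface modes span an infinite-dimensional space, but they all have $p=0$ and move with the fluid. Hence every ray is either a generalized broken bicharacteristic of the acoustic metric or a lift of a particle path.

### 7.3 A singularity which leaves a trail

On the Minkowski half-space $\{z\ge0\}$ with coordinates $(t,y,z)$, consider
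$$\partial_tu_1+\partial_yu_1=0,\qquad\partial_tu_2=u_1 .$$
Here $\mathsf K=\mathsf B=\mathbb C^2$. One solution is
$$u_1=\sqrt{(y-t)^2+z},\qquad u_2=\int_{y-t}^y\sqrt{\lambda^2+z}\,d\lambda .$$
At $t=0$ it is singular only at the origin. For $0<y<t$, integration gives $u_2=-\frac12z\log z$ plus a smooth function.

So for $t>0$ the set $\mathrm{WF}^\infty_b$ lies over the two boundary curves $y=0$ and $y=t$, while the singular support is the whole wedge $\{z=0,\ 0\le y\le t\}$. This wedge is exactly the region swept out by the layer rays from the origin. Hence the layer rays cannot be omitted from Corollary 1.3.
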